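\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sb}{\mathbb S^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Oh}{O(h^\infty)}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
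\DeclareMathOperator{\tr}{tr}

\title{A fractal Weyl law for the damped wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any compact hyperbolic surface, and for almost every smooth damping, we find the exact growth exponent of the number of eigenvalues of the damped wave equation whose imaginary part deviates from the mean damping by a given amount. The deviation ranges over an explicit interval. The exponent is given by an entropy, and is strictly smaller than the one in Anantharaman's upper bound. The main step holds for every nonconstant damping: it is a large deviation law for the singular values of the propagator at any multiple of the Ehrenfest time. It also shows that a nonconstant damping never makes all waves decay at the mean rate, whatever finite loss of derivatives is allowed.
\end{abstract}

\maketitle

\section{Results on the spectrum of the damped wave equation}

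Let $M=\Gamma\backslash\mathbb D$ be a compact connected surface of curvature $-1$, and let $a\in C^\infty(M,\R)$ have mean value $\bar a$. No sign is imposed on $a$. The equation
\begin{equation}\label{e:DWE}
(\partial_t^2-\Delta+2a\partial_t)v=0
\end{equation}
has a nonzero solution $e^{it\tau}u$ exactly when
$$P(\tau)=-\Delta-\tau^2+2i\tau a$$
is not injective. These numbers $\tau$ are the eigenvalues. They form a discrete subset of a horizontal strip, and $\Im\tau$ is the decay rate of the corresponding mode.

\subsection{Background}
The real parts obey Weyl's law: $O(\lambda^2)$ eigenvalues satisfy $|\Re\tau|\le\lambda$. Sj\"ostrand \cite{Sj00} proved that for all but $o(\lambda^2)$ of them $\Im\tau$ is close to $\bar a$. Anantharaman \cite{An} bounded the exceptions in terms of
$$H(\alpha)=\sup\Big\{h_{KS}(\mu):\ \int a\,d\mu=\alpha\Big\},$$
where $\mu$ runs over the invariant probability measures of the geodesic flow $G^t$ on $S^*M$, and $h_{KS}$ is the metric entropy. Summed over frequency windows, her theorem gives, for $\beta>\bar a$ in the range of the ergodic averages of $a$,
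\begin{equation}\label{e:An}
\sharp\{\tau:\ 0\le\Re\tau\le\lambda,\ \Im\tau\ge\beta\}\le\lambda^{1+H(\beta)+o(1)} .
\end{equation}
She asked for the true exponent (Question 1 of \cite{An}). She also asked whether the convergence of $\Im\tau$ to a constant forces the damping to be cohomologous to a constant (Question 3). The survey \cite{No} asks more generally for the accumulation points of $\Im\tau$.

Later work has mostly given further upper bounds. There are spectral gaps \cite{Sc,Ji,DJN} and a finer concentration around $\bar a$ \cite{Go}. For resonances of open surfaces there are improved fractal Weyl bounds \cite{Dy,Cu}. The lower bounds we know of come from the trace formula and concern twisted Laplacians with a large twisting form, on arithmetic surfaces \cite{An} and then on all hyperbolic surfaces \cite{GJ}. They produce fewer than $\lambda$ eigenvalues, and say nothing about weak perturbations. Here we obtain matching upper and lower bounds.

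\subsection{Semiclassical formulation}
Let $\Lambda=\max(-\Delta-\frac14,1)^{1/2}$. The variables $V_\pm=\partial_tv\pm i\Lambda v$ identify $H^1\times L^2$ with $\mathbf H=L^2(M)\oplus L^2(M)$. Equation \eqref{e:DWE} becomes $\partial_tV=i\cA V$, where
$$\cA=\cA_0+ia\begin{pmatrix}1&1\\1&1\end{pmatrix}+R_0\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\qquad
\cA_0=\begin{pmatrix}\Lambda&0\\0&-\Lambda\end{pmatrix},$$
and $R_0=-(\Delta+\Lambda^2)/2\Lambda$ has order $-1$. We count eigenvalues with their algebraic multiplicity for $\cA$.

Throughout, $\lambda$ is large, $h=1/\lambda$, and $n=\log\lambda$ is the Ehrenfest time. For an interval $I$ put
$$g_I(\tau)=(\pi\lambda)^{-1/2}\int_{\lambda I}e^{-(\tau-x)^2/\lambda}\,dx .$$
The entire function $g=g_{[1,2]}$ selects the frequencies between $\lambda$ and $2\lambda$.

\subsection{Results}
Suppose that $a$ is not constant, and let $\Pr$ denote the topological pressure of the geodesic flow. Put
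$$p(s)=\Pr(sa)-1,\qquad \alpha(s)=p'(s),\qquad \eta(s)=s\alpha(s)-p(s)=1-H(\alpha(s)),$$
$$\beta(s)=\alpha(s)-\tfrac12\operatorname{sgn}(s)\,\eta(s).$$
We have $p''>0$ (Section \ref{s:flow}). So $\beta$ increases strictly on $[-1,1]$, with $\beta(0)=\bar a$, between
$$\beta_-=\tfrac12\big(p'(-1)-p(-1)\big)<\bar a\qquad\text{and}\qquad\beta_+=\tfrac12\big(p'(1)+p(1)\big)>\bar a .$$

Let $(e_j)_{j\ge0}$ be a real orthonormal basis with $-\Delta e_j=\mu_j^2e_j$. Let $\omega_j$ be independent random variables, uniform on $[-1,1]$.

\begin{thm}[Fractal Weyl law]\label{t:main}
There is a sequence $c_j>0$, which depends only on $M$ and decays faster than every power of $j$, with the following property. For every $a_0\in C^\infty(M,\R)$, the damping $a=a_0+\sum_jc_j\omega_je_j$ almost surely satisfies
$$\lim_{\lambda\to\infty}\frac{\log\sharp\{\tau:\ 0\le\Re\tau\le\lambda,\ \Im\tau\ge\beta(s)\}}{\log\lambda}=1+H(\alpha(s))\qquad\text{for all }s\in\,]0,1[,$$
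$$\lim_{\lambda\to\infty}\frac{\log\sharp\{\tau:\ 0\le\Re\tau\le\lambda,\ \Im\tau\le\beta(s)\}}{\log\lambda}=1+H(\alpha(s))\qquad\text{for all }s\in\,]-1,0[.$$
The upper bounds contained in these limits hold for every nonconstant $a$.
\end{thm}

The law therefore holds on a prevalent subset of $C^\infty(M,\R)$, in the sense of \cite{HSY}. The metric is not perturbed and may be arithmetic, and the damping may be arbitrarily weak. Since $\alpha(s)$ is farther from $\bar a$ than $\beta(s)$, the exponent is strictly smaller than in \eqref{e:An}. It is larger than $1$ and decreases strictly with $|s|$. This answers Question 3 for almost every damping:

\begin{cor}
For almost every $a$, every point of the nontrivial interval $[\beta_-,\beta_+]$ is an accumulation point of $\Im\tau$ as $\Re\tau\to\infty$.
\end{cor}

For the evolution problem, the corresponding question has an answer without exceptions.

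\begin{thm}\label{t:decay}
Let $a\in C^\infty(M,\R)$ be any nonconstant function, let $\gamma>\beta_-$ and $m\in\mathbb N$. There is no subspace of finite codimension in $H^{m+1}\times H^m$ on which the solutions of \eqref{e:DWE} obey an estimate
$$\|(v,\partial_tv)(t)\|_{H^1\times L^2}\le Ce^{-\gamma t}\|(v,\partial_tv)(0)\|_{H^{m+1}\times H^m},\qquad t\ge0 .$$
In particular there is none for $\gamma=\bar a$.
\end{thm}

Both theorems come from the following statement on singular values. We allow the damping to vary with $\lambda$ in order to obtain uniformity later.

\begin{thm}\label{t:sing}
Let $L\geq1$. Let $a=a_\lambda$ be smooth real functions with $\|a\|_\infty\le L$ which are bounded in $H^{16L+20}(M)$. Assume that they converge uniformly, as $\lambda\to\infty$ (possibly along a sequence), to a function $a_*$ that is not cohomologous to a constant. Fix $s\in\,]0,1[$, and let $\alpha,\eta,\beta$ be the values at $s$ associated with $a_*$.

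For all $\eps>0$ and integers $K\ge1$ there is $\rho\in\,]\frac12,1[$ such that, for large $\lambda$ and $t=K\rho\log\lambda$:
\begin{enumerate}
\item[(i)] $\|e^{-it\cA}g(\cA)w\|\ge e^{(\beta-\eps)t}\|w\|$ on a subspace of dimension at least $\lambda^{2-\eta-\eps}$;
\item[(ii)] $\|e^{-it\cA}g(\cA)w\|\le\lambda^{L+1}e^{(\beta+\eps)t}\|w\|$ on a subspace of codimension at most $\lambda^{2-\eta+\eps}$.
\end{enumerate}
\end{thm}

\begin{rem}
The formula for $\beta$ can be read as follows. During one Ehrenfest time, a fraction $\lambda^{-\eta}$ of phase space is amplified by $\lambda^\alpha$. Only a fraction $\lambda^{-\eta}$ of the amplified mass lands in that region again, which leaves the gain $\lambda^{\alpha-\eta/2}$. The Haagerup--Larsen formula \cite{HL} predicts the same for a positive matrix multiplied by a random unitary matrix.

The upper bound adapts the Hilbert--Schmidt argument of Dyatlov \cite{Dy}. The new part is (i). We prove that the mass does come back, by a fourth moment estimate in which the sum over frequencies provides the cancellation. We then iterate by means of a family of cones, discarding a subspace of small dimension at each step. Randomness is used only to bound the resolvent. There we take from Sj\"ostrand \cite{Sj10} the idea that the symmetry $P(\tau)^t=P(\tau)$ makes multiplicative perturbations sufficient.
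\end{rem}

\begin{rem}
We count over all frequencies up to $\lambda$, whereas Question 1 is posed in \cite{An} for windows of bounded length. The cases $|s|\ge1$ are not treated; the analogue of the conjectures in \cite{JN,FW} would place the edges of the spectrum at $s=\pm2$. Our choice of $(c_j)$ is not explicit. Question 3 remains open for an individual damping, and so does the conjecture of \cite{An} on twisted Laplacians.
\end{rem}

\section{Note on symmetries and frequency cutoffs}\label{s:spec}
Changing $a$ into $-a$ conjugates the eigenvalues and replaces $\beta(s)$ by $-\beta(-s)$. After exchanging $V_+$ and $V_-$, it also turns $e^{it\cA}$ into $e^{-it\cA}$. It is therefore enough to study $s>0$.

Let $\cA'$ be any operator with $\|\cA'-\cA_0\|\le L_0-1$, where $L_0$ is fixed. Write $g_I(\tau)=\int\hat g_I(t)e^{-it\tau}dt$ and define $g_I(\cA')=\int\hat g_I(t)e^{-it\cA'}dt$. Equivalently,
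\begin{equation}\label{e:Cauchy}
e^{-it\cA'}g_I(\cA')=\frac1{2\pi i}\Big(\int_{\Im\tau=-L_0}-\int_{\Im\tau=L_0}\Big)e^{-it\tau}g_I(\tau)(\tau-\cA')^{-1}d\tau .
\end{equation}
We have $|t\hat g_I(t)|\le Ce^{-\lambda t^2/4}$, and $\|e^{-it\cA'}-e^{-it\cA_0}\|\le L_0|t|e^{L_0|t|}$ by Duhamel's formula. Hence
\begin{equation}\label{e:lip}
\|g_I(\cA')-g_I(\cA_0)\|=O(\lambda^{-1/2}).
\end{equation}
In a horizontal strip, $|g_I(\tau)-\one_{\lambda I}(\Re\tau)|\le C\exp(-\operatorname{dist}(\Re\tau,\lambda\partial I)^2/\lambda)$. For $\tilde g=g_{[3/4,9/4]}$, the Cauchy formula thus gives
\begin{equation}\label{e:gg}
\tilde g(\cA')g(\cA')=g(\cA')+\Oh .
\end{equation}

\section{Large deviations along geodesic rays}\label{s:flow}
If a H\"older function is not cohomologous to a constant, the associated function $p$ is analytic and $p''>0$ \cite{PP}. Equilibrium states have positive entropy, so $0<\eta(s)<1$ for $s\ne0$. A smooth function on $M$ is cohomologous to a constant only if it is constant \cite{GK}.

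From here to the end of the proof of Theorem \ref{t:sing}, we work under its assumptions, and $p,\alpha,\eta,\beta$ refer to the $C^1$ function $a_*$. When no argument is written, they are evaluated at $s$. We set
$$T=\rho n,\qquad k=\lambda^2e^{-\eta T}.$$

Give the boundary $\Sb$ of $\mathbb D$ the uniform probability measure $db$. Let $S_t(b)$ be the integral of $a_*$ over the first $t$ units of length of the ray from the origin to $b$, and put $S=S_T$. The function $S_t$ varies by $O(1)$ on arcs of length $O(e^{-t})$. It also changes by $O(1)$ if the origin is moved within a compact set.

We use the shadow lemma for Gibbs densities \cite[Chapters 3 and 6]{PPS}. For every $s'\in\R$ there is a measure on $\Sb$ that gives each arc of length $e^{-t}$ a mass $\asymp e^{s'S_t(b)-t\Pr(s'a_*)}$, where $b$ is any point of the arc. Cut an arc $\cJ$ of length $e^{-t_0}$ into arcs of length $e^{-t}$, cut these into arcs of length $e^{-T}$, and add the masses. For $0\le t_0\le t\le T$ this gives
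\begin{equation}\label{e:gibbs}
\frac1{|\cJ|}\int_\cJ e^{s_1(S_t-S_{t_0})+s_2(S_T-S_t)}db\ \asymp\ e^{(t-t_0)p(s_1)+(T-t)p(s_2)} .
\end{equation}
For $s'\in[0,1]$ and $0<x<1$, define
\begin{align*}
D_{s',t_0}&=e^{s'(S_T-S_{t_0})-(T-t_0)p(s')},\\
\cG_{s',t_0}(x)&=\{b:\ |S_t-S_{t_0}-(t-t_0)\alpha(s')|\le xT\text{ for all }t\in[t_0,T]\}.
\end{align*}
By \eqref{e:gibbs}, the mean of $D_{s',t_0}$ over $\cJ$ is $\asymp1$.

\begin{lem}\label{l:cher}
There is $c_*>0$, depending only on $a_*$, such that for fixed $s',x$ and large $T$,
$$\int_{\cJ\setminus\cG_{s',t_0}(x)}D_{s',t_0}\,db\le|\cJ|e^{-c_*x^2T}.$$
\end{lem}
\begin{proof}
Choose $C_1\ge1$ with $p(s'+u)\le p(s')+u\alpha(s')+C_1u^2$ for $|u|\le1$. Apply \eqref{e:gibbs} with $s_1=s'\pm x/2C_1$ and $s_2=s'$. By Markov's inequality, a deviation at a given time $t$ contributes at most $C|\cJ|e^{-x^2T/4C_1}$. It suffices to sum over $t\in t_0+\mathbb N$.
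\end{proof}

On $\cG=\cG_{s,0}(x)$ we have $|\log D_{s,0}-\eta T|\le xT$. The lemma and \eqref{e:gibbs} therefore give, for every arc $\cJ$,
\begin{equation}\label{e:G}
|\cG|\ge ce^{-\eta T-xT},\qquad|\cG\cap\cJ|\le C|\cJ|^{1-\eta}e^{-\eta T+2xT}.
\end{equation}
The second bound is trivial when $|\cJ|\le e^{-T}$. Finally, since $0<s<1$ and $p(s)=s\alpha-\eta$, for $x\in\R$ we have
\begin{equation}\label{e:trunc}
|\{S\ge(\alpha+x)T\}|\le Ce^{-(\eta+sx)T},\qquad\int_{S\le(\alpha+x)T}e^S\,db\le Ce^{(\alpha-\eta+(1-s)x)T}.
\end{equation}

\section{Averaging}\label{s:ave}
The classes $\Psi_\delta$ are recalled in Section \ref{s:symb}. Fix $\rho\in\,]\frac12,1[$, a small $\delta_0>0$, and a smooth real function $q$ with $\|q-a_*\|_\infty\le\delta_0$. Take a real $\phi\in C_0^\infty(]0,\infty[)$ equal to $1$ on $[\frac18,8]$, and put
$$q(u)=e^{iu\Lambda}\phi(h\Lambda)\,q\,\phi(h\Lambda)e^{-iu\Lambda},\qquad Q_+=\int_0^Tq(u)\,du,\qquad Q_-=\int_{-T}^0q(u)\,du .$$
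Consider more generally $W=\int_\cI\varpi(u)q(u)\,du$, where $\cI$ is an interval and $\varpi$ is real with $|\varpi|\le1$. Write $B^W=e^WBe^{-W}$.

\begin{lem}\label{l:conj}
Assume $|\cI|\le\rho'n$ with $\rho'<1$. Let $B=q(u)$ with $u\in\cI$, or let $B\in\Psi_c$ with $[-cn,cn]\subset\cI$. Then $B^W=B+O(h^\kappa)$ for some $\kappa>0$.
\end{lem}
\begin{proof}
Conjugate by the wave group so as to move the centre of $\cI$ to $0$. By Egorov's theorem, $B$ and $W/n$ then belong to $\Psi_\delta$ for $\rho'/2<\delta<1/2$. So the $j$-fold commutator of $W$ with $B$ is $O((nh^{1-2\delta})^j)$. Expand $e^{xW}Be^{-xW}$ at $x=0$ by Taylor's formula. Since $\|e^{\pm xW}\|\le h^{-L-1}$ for $0\le x\le1$, the remainder is negligible at a high enough order.
\end{proof}

The next lemma uses only a fixed number of derivatives of $a$, however close $\rho$ is to $1$.

\begin{lem}\label{l:rough}
If $0\in\cI$ and $|\cI|\le T$, then $\|a^W-a\|=o(1)$ and $\|R_0^W-R_0\|=o(1)$.
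\end{lem}
\begin{proof}
First let $B\in\Psi_c$ with $0<c\le\frac18$. Write $W=W_1+W_2$, where $W_1$ is the integral over $\cI\cap\{|u|\le(1-2c)n\}$. Then $\|W_2\|\le2c(L+1)n$. The convex hull of this smaller interval and $[-cn,cn]$ has length at most $\max(\rho,1-c)n$. So $B^{W_1}$ is bounded, by Lemma \ref{l:conj}. The same lemma gives $W_2^{xW_1}=W_2+o(1)$. Integrating
$$\frac d{dx}\big(e^{xW}e^{-xW_1}\big)=e^{xW}e^{-xW_1}\,W_2^{xW_1},$$
we bound $e^We^{-W_1}$ and its inverse by $2e^{\|W_2\|}$. Thus
\begin{equation}\label{e:rough}
\|B^W\|\le Ch^{-4c(L+1)} .
\end{equation}

Let $\phi_2\in C_0^\infty(]0,\infty[)$ equal $1$ near $\supp\phi$. Suppose that $B$ is multiplication by a function whose derivatives of order $j$ are $O(h^{-cj})$. Then $\phi_2(h\Lambda)B\in\Psi_c$, and the products of $(1-\phi_2(h\Lambda))B$ with $W$, on either side, are $\Oh$. So \eqref{e:rough} and Lemma \ref{l:conj} apply to such $B$. The same splitting and Lemma \ref{l:conj} prove the claim for $R_0$.

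Put $m=16L+20$, $\gamma_i=2^{-i}/8$ and $a_i=\one(\sqrt{-\Delta}\le h^{-\gamma_i})a$. Fix $i_0$ with $2\gamma_{i_0}<1-\rho$. We use the embedding $H^2\subset L^\infty$ to estimate three kinds of terms.
\begin{itemize}
\item The remainder $a-\one(\sqrt{-\Delta}\le h^{-1/8})a$ is $O(h^{(m-2)/8})$, and $\|e^W\|\|e^{-W}\|\le h^{-2L-2}$. So its conjugate is $o(1)$.
\item For $0\le i<i_0$, the derivatives of order $j$ of $a_i-a_{i+1}$ are $O(h^{\gamma_i(m-2)/2-\gamma_ij})$. So its conjugate is $o(1)$, by \eqref{e:rough}.
\item Lemma \ref{l:conj} gives $a_{i_0}^W=a_{i_0}+o(1)$.
\end{itemize}
Since $a_{i_0}=a+o(1)$, the lemma follows.
\end{proof}

Let $\cV$ be the range of $\one_{[1/2,3]}(h\Lambda)$. Take $\phi_1\in C_0^\infty(]\frac12,3[)$, with $0\le\phi_1\le1$, equal to $1$ on $[\frac23,\frac52]$. For $w\in\mathbf H$ put
$$V(t)=e^{-it\cA}g(\cA)w,\qquad v_j=\phi_1(h\Lambda)V_+(jT)\in\cV\qquad(0\le j\le K).$$
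We let $W$ act diagonally on $\mathbf H$.

\begin{prop}\label{p:dyn}
Up to errors $\Oh\|w\|$, we have $\|v_j\|=(1+o(1))\|V(jT)\|$ and, for $\sigma\in\{\frac12,1\}$,
$$\|e^{(\sigma-1)Q_-}v_{j+1}\|=e^{O(\delta_0n)}\|e^{\sigma Q_+}v_j\|.$$
\end{prop}
\begin{proof}
For $0\le t\le T$ let
$$W=W(t)=\sigma\int_0^{T-t}q(u)\,du+(\sigma-1)\int_{-t}^0q(u)\,du,\qquad Z(t)=e^{W(t)}V(jT+t).$$
Thus $W(0)=\sigma Q_+$ and $W(T)=(\sigma-1)Q_-$. Since $i[\Lambda,q(u)]=q'(u)$, the operator $[\Lambda,W]$ is a combination of $q(T-t)$, $q(0)$ and $q(-t)$, and
$$\partial_tW+i[\Lambda,W]=-q(0).$$
Lemma \ref{l:conj} gives
$$\Lambda^W-\Lambda=\int_0^1[W,\Lambda]^{xW}dx=[W,\Lambda]+o(1),\qquad(\partial_te^W)e^{-W}=\partial_tW+o(1).$$
With Lemma \ref{l:rough}, we obtain $\cA^W=\cA_0+O(1)$ and
$$\partial_tZ=(-i\cA_0+\mathbf B)Z,$$
where $\mathbf B$ is bounded and has upper left entry $a-q(0)-iR_0+o(1)$.

By \eqref{e:gg}, $Z=\tilde g(\cA^W)Z+\Oh\|w\|$. By \eqref{e:lip} it follows that
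\begin{equation}\label{e:loc}
\|Z-(\phi_1(h\Lambda)Z_+,0)\|\le o(1)\|Z\|+\Oh\|w\| .
\end{equation}
On $\cV$, the quadratic form of $q(0)$ equals that of $q$, and $R_0=O(h)$. Hence
$$\big|\partial_t\|Z\|^2\big|\le2\big(\|a-q\|_\infty+o(1)\big)\|Z\|^2+\Oh\|w\|^2 ,$$
and Gronwall's inequality compares $\|Z(0)\|$ with $\|Z(T)\|$.

At both ends $\phi_1(h\Lambda)^W=\phi_1(h\Lambda)+o(1)$, by Lemma \ref{l:conj}. So \eqref{e:loc} allows us to replace $\|Z(0)\|$ by $\|e^{\sigma Q_+}v_j\|$, and $\|Z(T)\|$ by $\|e^{(\sigma-1)Q_-}v_{j+1}\|$. The first assertion is \eqref{e:loc} with $W=0$.
\end{proof}

\section{Passing to the boundary}\label{s:bdry}
Let $\mathsf P(z,b)=(1-|z|^2)/|z-b|^2$ be the Poisson kernel. Helgason's transform \cite[Introduction, \S4]{He} is
$$\cF u(r,b)=\int_{\mathbb D}u(z)\mathsf P(z,b)^{\frac12-ir}d\mathrm{vol}(z).$$
For either sign, it satisfies
$$\|u\|^2=\frac1{2\pi}\int_0^\infty\!\!\int_{\Sb}|\cF u(\pm r,b)|^2r\tanh(\pi r)\,db\,dr .$$
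Fix a real $\chi\in C_0^\infty(\mathbb D)$ with $\sum_{\gamma\in\Gamma}\chi^2\circ\gamma=1$, so that $\|\chi v\|_{L^2(\mathbb D)}=\|v\|_{L^2(M)}$. Fix $\psi_0\in C_0^\infty(]\frac14,4[)$, with $0\le\psi_0\le1$, equal to $1$ on $[\frac13,\frac72]$. For a small fixed $\theta>0$, let $\cR=\theta\mathbb Z\cap[\lambda/4,4\lambda]$. Define $J^\pm:L^2(M)\to\bigoplus_{r\in\cR}L^2(\Sb)$ by
$$J^\pm v(r,b)=\Big(\frac\theta{2\pi}r\tanh(\pi r)\psi_0(hr)\Big)^{1/2}\cF(\chi v)(\pm r,b).$$
Functions of $b$ act on the direct sum by multiplication.

\begin{lem}\label{l:J}
\begin{enumerate}
\item[(a)] $\|J^\pm\|\le1+\Oh$, and $(J^\pm)^*J^\pm v=v+\Oh\|v\|$ for $v\in\cV$.
\item[(b)] $J^+=\cB J^-+\Oh$, where $\cB=\bigoplus\cB_r$ is uniformly bounded and $\cB_r$ has kernel
$$C_r\,\chi_0(b,b')|b-b'|^{-1+2ir}.$$
Here $|C_r|^2=O(\lambda)$, and $\chi_0$ is a fixed smooth function vanishing near the diagonal.
\item[(c)] Let $A\subset\Sb$ have $h$-neighbourhood $A_h$. Then $\|\one_AJ^\pm v\|=\Oh\|v\|$ on a subspace of codimension at most $Cn^2\lambda^2|A_h|$.
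\end{enumerate}
\end{lem}
\begin{proof}
(a) As a function of $r$, $\cF(\chi v)$ has its Fourier transform supported in a fixed interval. For small $\theta$, Poisson summation replaces the sum over $r$ in $\la J^\pm v,J^\pm v'\ra$ by an integral, with error $\Oh$. If $v\in\cV$, then $\chi v$ has semiclassical frequencies in $[\frac12,3]$, so $\psi_0$ can be replaced by $1$. Plancherel's formula concludes.

(b) For $\Re\zeta>\frac12$, a M\"obius change of variable gives
$$\int|b-b'|^{2\zeta-2}\mathsf P(z,b')^\zeta db'=\frac{\Gamma(2\zeta-1)}{\Gamma(\zeta)^2}\mathsf P(z,b)^{1-\zeta}.$$
Continue this identity analytically to $\zeta=\frac12+ir$. The inverse $C_r$ of the constant satisfies $|C_r|^2=4\pi r\tanh\pi r$. For $z\in\supp\chi$ and $b'$ near $b$, use the smooth coordinate $X=\pm|b-b'|\mathsf P(z,b')^{1/2}$. The part of the integral near $b$ becomes the Mellin transform of a smooth compactly supported function of $X$, so it is $O(r^{-\infty})$. This proves the formula. The mixed second derivative of $\log|b-b'|$ does not vanish, so $\cB_r$ is bounded by H\"ormander's $L^2$ estimate for oscillatory integrals.

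(c) The function $J^\pm v(r,\cdot)$ extends holomorphically to a complex $h$-neighbourhood of $\Sb$, where it is $O(\lambda^{1/2}\|v\|)$. Cover $A$ by $O(\lambda|A_h|)$ arcs of length $h/100$. For each $r\in\cR$, require the first $\lceil n^2\rceil$ Taylor coefficients to vanish at the centre of each arc. Cauchy's inequalities then bound the function on $A$ by $C\lambda^{1/2}2^{-n^2}\|v\|$.
\end{proof}

Let $y_{r,b}\in C^\infty(M)$ be the sum of the $\Gamma$-translates of $\chi\mathsf P(\cdot,b)^{\frac12+ir}$. Then $\cF(\chi v)(r,b)=\la v,y_{r,b}\ra$. The following lemma is proved in the appendix.

\begin{lem}\label{l:plane}
Uniformly in $r\in\cR$ and $b\in\Sb$, we have $\one\big(|Q_+-S(b)|\ge2\delta_0n\big)\,y_{r,b}=\Oh$.
\end{lem}

\begin{lem}\label{l:comp}
For $|\sigma|\le1$ and $v\in\cV$, we have $\|e^{\sigma S}J^\pm v\|=e^{O(\delta_0n)}\|e^{\sigma Q_\pm}v\|$.
\end{lem}
\begin{proof}
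Cut $\R$ into consecutive intervals $I_i$ of length $\delta_0n$. Only $O(1/\delta_0)$ of them meet the range of $S$ or the spectrum of $Q_+$. By Lemma \ref{l:plane},
$$\one_{I_i}(S)J^+\one_{I_j}(Q_+)=\Oh\qquad\text{when }|i-j|\ge3 .$$
So $\|e^{\sigma S}J^+e^{-\sigma Q_+}\|\le e^{C\delta_0n}$ for both signs of $\sigma$, which gives one inequality. For the other, write $v=(J^+)^*J^+v+\Oh\|v\|$ and use the adjoint estimate. Complex conjugation exchanges $(Q_+,J^+)$ with $(Q_-,J^-)$.
\end{proof}

We can now state what is needed from the wave equation. The auxiliary function $q$ no longer appears.

\begin{prop}\label{p:transfer}
Fix $\rho$ and $K$.
\begin{enumerate}
\item[(a)] For $\sigma\in\{\frac12,1\}$, up to errors $\Oh\|w\|$,
$$\|e^{(\sigma-1)S}J^-v_{j+1}\|=e^{o(n)}\|e^{\sigma S}J^+v_j\| .$$
\item[(b)] For each $\eps>0$ and large $\lambda$, there is a subspace of $\mathbf H$ of dimension at least $ke^{-\eps T/2}$ on which $\|v_0\|\ge\frac12\|w\|$ and
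$$\|e^{-S/2}J^-v_0\|\le e^{(-\alpha/2+\eps)T}\|v_0\| .$$
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from Proposition \ref{p:dyn} and Lemma \ref{l:comp}, since $\delta_0$ is arbitrary.

For (b), let $\tilde S=\int_{-T/2}^{T/2}q\circ G^udu$ and
$$X=\{(z,\xi)\in T^*M:\ \tfrac54\le|\xi|\le\tfrac74,\ |\tilde S-\alpha T|\le3\delta_0n\}.$$
By \eqref{e:G} and the invariance of the Liouville measure, $\mathrm{vol}\,X\ge ce^{-(\eta+\delta_0)T}$. Take $\delta\in\,]\rho/2,1/2[$ and a maximal $h^\delta$-separated subset of $X$. It has at least $c\lambda^{4\delta}\,\mathrm{vol}\,X$ points. This exceeds $ke^{-\eps T/2}$ when $\delta_0$ and $\frac12-\delta$ are small.

The Gaussian wave packets $y_i$ centred at these points are orthonormal modulo $\Oh$. Let $w$ belong to the span of the vectors $(e^{-iT\Lambda/2}y_i,0)$. Lemma \ref{l:ell} gives
$$\|e^{-Q_-/2}w\|\le2e^{-\alpha T/2+2\delta_0n}\|w\| .$$
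By \eqref{e:lip}, $\|g(\cA)w-w\|=o(1)\|w\|$. For $W=-Q_-/2$ we also have $e^Wg(\cA)w=g(\cA^W)e^Ww$, and the operators $g(\cA^W)$ and $\phi_1(h\Lambda)^W$ are bounded. Lemma \ref{l:comp} finishes the proof.
\end{proof}

\section{One Ehrenfest time}\label{s:step}
\begin{prop}\label{p:step}
Let $\eps>0$ be small, in terms of $a_*$ and $s$ only, and assume $n-T\le\eps T$. For large $\lambda$ there is a subspace of $\cV$, of codimension at most $Cke^{-\eps T}$, whose elements $v$ have the following properties.
\begin{enumerate}
\item[(A)] $\|e^{S/2}J^+v\|\le e^{(\beta+\eps^{1/11})T}\|e^{-S/2}J^-v\|$.
\item[(B)] If
\begin{equation}\label{e:cone}
\|e^{-S/2}J^-v\|\le e^{(-\alpha/2+\eps)T}\|v\|,
\end{equation}
then $\|e^SJ^+v\|\ge e^{(\beta-\eps^{1/11})T}\|v\|$.
\end{enumerate}
\end{prop}

We use the following fact several times. An operator $Z$ has at most $\|Z\|_\HS^2/\vartheta^2$ singular values larger than $\vartheta$. So $\|Zf\|\le\vartheta\|f\|$ on a subspace of that codimension. Taking preimages under linear maps does not increase codimension.

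The kernel of $\cB_r$ is $O(\lambda^{1/2})$ and $\sharp\cR=O(\lambda)$. Hence, for nonnegative functions $F_1,F_2$ on $\Sb$,
\begin{equation}\label{e:HS}
\|F_1^{1/2}\cB F_2^{1/2}\|_\HS^2\le C\lambda^2\int F_1\int F_2 .
\end{equation}
All our weights lie between two fixed powers of $h$, so errors $\Oh\|v\|$ can be absorbed.

\begin{proof}[Proof of (A)]
Put $A=\{S\ge(\alpha+\eps^{3/4})T\}$. By \eqref{e:trunc} and Lemma \ref{l:J}(c), we may assume that $\one_AJ^\pm v=\Oh\|v\|$. Then
$$e^{S/2}J^+v=Ze^{-S/2}J^-v+\Oh\|v\|,\qquad Z=\one_{A^c}e^{S/2}\cB e^{S/2}\one_{A^c}.$$
By \eqref{e:HS} and \eqref{e:trunc},
$$\|Z\|_\HS^2\le C\lambda^2e^{2(\alpha-\eta+\eps^{3/4})T}=Cke^{2(\beta+\eps^{3/4})T}.$$
Take $\vartheta=e^{(\beta+\eps^{3/4}+\eps)T}$.
\end{proof}

For (B) we shall bound $e^{2S}$ from below by a multiple of a density $F$. This density lives on a set slightly larger in dimension than the one that carries $J^-v$. Put
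$$x=\eps^{1/4},\qquad y=\eps^{1/10},\qquad s'=s-y,\qquad\eta'=\eta(s'),\qquad t_0=yT,$$
$$\cG=\cG_{s,0}(x),\qquad F=D_{s',t_0}\one_{\cG_{s',t_0}(x)} .$$
Since $\frac d{ds}\eta(s)=sp''(s)>0$, we have $\eta-\eta'\ge cy$. Let $F^\flat(b)$ be the mean of $F$ over the arc of length $e^{-t_0}$ centred at $b$. By Lemma \ref{l:cher},
\begin{equation}\label{e:flat}
c\le F^\flat\le C .
\end{equation}
Moreover, for $\nu\ge1$,
\begin{equation}\label{e:frost}
\text{the mean of $F$ over any arc of length $1/\nu$ is at most }C\nu^{\eta'}e^{xT}.
\end{equation}
Indeed, write $\nu=e^t$. For $t\le t_0$ this follows from \eqref{e:flat}. For $t_0\le t\le T$, the mean is at most $Ce^{s'(S_t-S_{t_0})-(t-t_0)p(s')}$ by \eqref{e:gibbs}, and we evaluate this at a point of $\cG_{s',t_0}(x)$. For $t\ge T$ we use $F\le e^{(\eta'+x)T}$.

Where $F\neq0$ we have $S\ge(\alpha-Cy)T$. Hence
\begin{equation}\label{e:minor}
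e^{2S}\ge e^{(2\alpha-\eta-Cy)T}F=e^{(2\beta-Cy)T}F .
\end{equation}

\begin{lem}[Fourth moment]\label{l:four}
The operator $Z=\one_\cG\cB^*(F-F^\flat)\cB\one_\cG$ satisfies $\|Z\|_\HS^2\le ke^{-3\eps T}$.
\end{lem}
\begin{proof}
Fix $b',b''\in\cG$, and put $u=|b'-b''|$ and $\nu=\lambda u$. The kernel of the $r$-th block of $Z$ is
$$Z_r(b',b'')=|C_r|^2\int(F-F^\flat)(b)\,\mathsf m(b)e^{ir\psi(b)}db,\qquad\psi(b)=2\log\frac{|b-b''|}{|b-b'|}.$$
The amplitude $\mathsf m$ is bounded in $C^1$ and independent of $r$. It is supported in at most two arcs, at a fixed distance from $b'$ and $b''$. In angular coordinates,
$$|\psi'(b)|=\Big|\frac{\sin\frac{b'-b''}2}{\sin\frac{b-b'}2\,\sin\frac{b-b''}2}\Big| .$$
So on each of these arcs $\psi$ is bounded and monotone, and $|\psi'|\asymp u$.

Suppose first that $\nu\ge e^{t_0/2}$. Majorize $\one_\cR$ on $\theta\mathbb Z$ by $\Phi(r/\lambda)$, where $\Phi\ge0$ is a Schwartz function with compactly supported Fourier transform. Poisson summation gives
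$$\sum_{r\in\cR}\Big|\int F\,\mathsf m\,e^{ir\psi}db\Big|^2\le C\lambda\iint F(b)F(\tilde b)\,db\,d\tilde b ,$$
where the integral is over the $b,\tilde b\in\supp\mathsf m$ such that $\psi(b)-\psi(\tilde b)$ is within $C/\lambda$ of $2\pi\theta^{-1}\mathbb Z$. For fixed $b$, the point $\tilde b$ lies in $O(1)$ arcs of length $O(1/\nu)$. By \eqref{e:frost}, the sum is at most $C\lambda\nu^{\eta'-1}e^{xT}$. The same bound holds for $F^\flat$. Thus
\begin{equation}\label{e:far}
\sum_r|Z_r(b',b'')|^2\le C\lambda^2u^{-1}\nu^{\eta'}e^{xT}.
\end{equation}

Suppose next that $\nu\le e^{t_0/2}$. Transfer the averaging from $F$ to $\mathsf m\,e^{ir\psi}$, whose derivative is $O(1+\nu)$. This gives $|Z_r|\le C\lambda e^{-t_0}(1+\nu)$, and so
\begin{equation}\label{e:near}
\sum_r|Z_r(b',b'')|^2\le C\lambda^2u^{-1}\nu(1+\nu)^2e^{-2t_0}.
\end{equation}

By \eqref{e:G} and $n-T\le\eps T$, the pairs in $\cG\times\cG$ at distance at most $u$ have measure at most
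$$Cu^{1-\eta}e^{-2\eta T+4xT}\le Cu\,\nu^{-\eta}e^{-\eta T+5xT}.$$
Integrate \eqref{e:far} and \eqref{e:near} over dyadic ranges of $\nu$. We obtain
\begin{align*}
\|Z\|_\HS^2&\le Cke^{6xT}\Big(\sum_{\nu\ge e^{t_0/2}}\nu^{\eta'-\eta}+e^{-2t_0}\sum_{\nu\le e^{t_0/2}}\nu^{1-\eta}(1+\nu)^2\Big)\\
&\le C_\eps ke^{6xT}\big(e^{-cy^2T/2}+e^{-yT/2}\big).
\end{align*}
Since $y^2=\eps^{1/5}$ is much larger than $x=\eps^{1/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of (B)]
Normalize $\|v\|=1$ and put $f=J^-v$. By Lemma \ref{l:J}, $\|f\|$ and $\|\cB f\|$ are $1+o(1)$. Let
$$A_-=\{S<(\alpha-\eps^{3/4})T\},\qquad A=\Sb\setminus(A_-\cup\cG).$$
On the $h$-neighbourhood $A_h$ we have $D_{s,0}\ge e^{(\eta-2\eps^{3/4})T}$, and $A_h$ does not meet $\cG_{s,0}(x/2)$. By Lemma \ref{l:cher},
$$|A_h|\le e^{(-\eta+2\eps^{3/4}-c_*\eps^{1/2}/4)T}\le e^{-(\eta+2\eps)T}.$$
So Lemma \ref{l:J}(c) allows us to assume that
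$$f=f_1+f_2+\Oh,\qquad f_1=\one_{\cG\setminus A_-}f,\qquad f_2=\one_{A_-}f .$$

We first show that $f_2$ is negligible. By \eqref{e:cone}, $\|f_2\|\le e^{(\eps-\eps^{3/4}/2)T}=o(1)$. By \eqref{e:HS} and \eqref{e:trunc},
$$\|F^{1/2}\cB\one_{A_-}e^{S/2}\|_\HS^2\le Cke^{(\alpha-(1-s)\eps^{3/4})T}.$$
Apply this operator to $e^{-S/2}f$ and use \eqref{e:cone} again. After imposing at most $ke^{-\eps T}$ linear conditions on $v$, we get
$$\|F^{1/2}\cB f_2\|^2\le Ce^{(3\eps-(1-s)\eps^{3/4})T}=o(1).$$
The hypothesis $s<1$ is essential here.

By Lemma \ref{l:four}, at most $ke^{-\eps T}$ further conditions ensure that $\|Zf_1\|\le e^{-\eps T}\|f_1\|$. Since $\|\cB f_1\|=1+o(1)$, \eqref{e:flat} gives
$$\|F^{1/2}\cB f_1\|^2=\la F^\flat\cB f_1,\cB f_1\ra+\la Zf_1,f_1\ra\ge c-o(1).$$
Therefore $\|F^{1/2}J^+v\|^2\ge c/2$. Now \eqref{e:minor} proves (B), because $Cy<\eps^{1/11}$ for small $\eps$.
\end{proof}

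\section{Iteration}\label{s:iter}
\subsection{Proof of Theorem \ref{t:sing}}
Put $\eps_{j+1}=\eps_j^{1/12}$. Choose $\eps_0$ so small that $\eps_K\le\eps/2$ and that Proposition \ref{p:step} applies to each of $\eps_0,\dots,\eps_K$. Choose $\rho$ with $n-T\le\eps_0T$. For $0\le j<K$, require $v_j$ to lie in the subspace given by that proposition for $\eps_j$. This defines a subspace $E\subset\mathbf H$ of codimension at most $CKke^{-\eps_0T}\le\lambda^{2-\eta+\eps}$.

Let $w\in E$ and $N_j=\|e^{-S/2}J^-v_j\|$. Property (A) and Proposition \ref{p:transfer}(a) with $\sigma=\frac12$ give
\begin{equation}\label{e:N}
N_{j+1}\le e^{(\beta+\eps_j^{1/11}+o(1))T}N_j+\Oh\|w\| .
\end{equation}
Since $|S|\le LT$, the quantities $N_j$ and $\|v_j\|$ differ by a factor of at most $2\lambda^{L/2}$. With the first assertion of Proposition \ref{p:dyn}, this proves (ii).

Now intersect $E$ with the subspace given by Proposition \ref{p:transfer}(b) for $\eps_0$. The intersection has dimension at least
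$$ke^{-\eps_0T/2}-CKke^{-\eps_0T}\ge\lambda^{2-\eta-\eps}.$$
On it we prove by induction that $\|v_j\|\ge h^{C_j}\|w\|$ for some constants $C_j$, which absorbs the errors $\Oh\|w\|$, and that
$$N_j\le e^{(-\alpha/2+\eps_j)T}\|v_j\| .$$
This holds for $j=0$. If it holds for $j$, then (B) and Proposition \ref{p:transfer}(a) with $\sigma=1$ give
$$\|v_{j+1}\|\ge e^{(\beta-\eps_j^{1/11}-o(1))T}\|v_j\| .$$
Dividing \eqref{e:N} by this inequality proves the claim for $j+1$, since $\eps_j+2\eps_j^{1/11}<\eps_{j+1}$. Multiplying the $K$ lower bounds proves (i).\qed

\subsection{Proof of Theorem \ref{t:decay}}
Apply Theorem \ref{t:sing} to the fixed damping $-a$, and let $\cA$ be its generator. By Section \ref{s:spec}, $e^{-it\cA}$ is the forward evolution for $a$. Choose $s<1$ and $\eps>0$ such that the value $\beta$ associated with $-a$ exceeds $-\gamma+2\eps$.

The data $g(\cA)w$, with $w$ as in (i), form a space whose dimension tends to infinity. So it meets any given subspace of finite codimension nontrivially. By \eqref{e:Cauchy} applied to $\tau^mg(\tau)$, these data have norm $O(\lambda^{m+1})\|w\|$ in $H^{m+1}\times H^m$. The decay estimate would then imply $e^{\eps t}\le C\lambda^{m+1}$. Since $t\ge Kn/2$, this is false for $K>2(m+1)/\eps$.\qed

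\subsection{The upper bound in Theorem \ref{t:main}}
Fix a nonconstant $a$. Let $N$ be the number of eigenvalues with $1.1\lambda\le\Re\tau\le1.9\lambda$ and $\Im\tau\ge\beta+2\eps$. They give $N$ eigenvalues of the compact operator $e^{-it\cA}g(\cA)$, each of modulus at least $\frac12e^{(\beta+2\eps)t}$.

All singular values of this operator are at most $2e^{L_0t}$. If $K$ is large, (ii) shows that all but $\lambda^{2-\eta+\eps}$ of them are at most $\frac12e^{(\beta+3\eps/2)t}$. By Weyl's inequality, the product of the moduli of $N$ eigenvalues is at most the product of the $N$ largest singular values. Hence $N\le C_\eps\lambda^{2-\eta+\eps}$.

Sum this over a geometric sequence of frequencies. Given $s_0\in\,]0,1[$, use it with $s<s_0$ and $\beta(s)+2\eps<\beta(s_0)$, and let $s\to s_0$. The exponent obtained is $2-\eta(s_0)=1+H(\alpha(s_0))$.\qed

\section{The resolvent under a random perturbation}\label{s:res}
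Let $\ell\ge1$ be any nondecreasing function tending to infinity, and put $c_j=(2+\mu_j)^{-\ell(\mu_j)}$. The functions $a=a_0+\sum c_j\omega_je_j$ form a bounded subset of $C^\infty(M)$. Fix $L_0$ as in Section \ref{s:spec} for all of them, and let
$$\Omega_\lambda=[\lambda/4,4\lambda]+i[-2L_0,2L_0].$$

\begin{prop}\label{p:res}
There is a constant $C$ such that almost surely, for all large $\lambda\in2^{\mathbb N}$,
$$\int_{\Omega_\lambda}\|(\cA-\tau)^{-1}\|^{2/3}\,d\Re\tau\,d\Im\tau\le\lambda^{C\ell(\lambda^7)} .$$
\end{prop}

\begin{lem}\label{l:pot}
Let $R,B\ge1$, and let $F$ be holomorphic in $\{|t|<4R\}$. Assume that $\log|F|\le B$, and that $\log|F(t_*)|\ge-B$ for some $|t_*|\le R$. Then
$$\int_{-R}^R\Big(\big|\log|F|\big|+|(\log F)''|^{1/3}\Big)dt\le C_RB .$$
\end{lem}
\begin{proof}
By Jensen's formula, $F$ has $O(B)$ zeros $t_i$ in $\{|t|<3R\}$. Write $F=e^{F_1}\prod(t-t_i)$ there. By the maximum principle and the Borel--Carath\'eodory inequality, $\Re F_1$ and $F_1''$ are $O(B)$ on $\{|t|\le2R\}$. The functions $\log|t-t_i|$ and $|t-t_i|^{-2/3}$ are uniformly integrable on $[-R,R]$, and the cube root is subadditive.
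\end{proof}

\begin{proof}[Proof of Proposition \ref{p:res}]
Fix $\tau\in\Omega_\lambda$ and write $P=P(\tau)$. Solving the system $(\cA-\tau)V=V'$ gives $\|(\cA-\tau)^{-1}\|\le\lambda^C(1+\|P^{-1}\|)$. By Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma, it suffices to prove
\begin{equation}\label{e:mom}
\mathbb E\|P^{-1}\|^{2/3}\le\lambda^{C\ell(\lambda^7)}
\end{equation}
uniformly in $\tau$, for large $\lambda$.

\emph{Reduction to a matrix.} Let $\Pi=\one(\sqrt{-\Delta}\le10\lambda)$ and $\Pi'=1-\Pi$. For complex $a$ in any fixed ball of $L^\infty$, the operator $\Pi'P\Pi'$ is invertible on the range of $\Pi'$. Its inverse has norm $O(\lambda^{-2})$ from $L^2$ to $L^2$, and $O(1)$ from $L^2$ to $H^2$. On the range of $\Pi$ define
$$Y=\Pi-(\Pi'P\Pi')^{-1}\Pi'P\Pi,\qquad\cM=Y^tPY=\Pi PY,\qquad d(a)=\det\cM ,$$
where $t$ denotes the bilinear transpose. The matrix $\cM$ is symmetric, has size $O(\lambda^2)$, and is holomorphic in $a$. We have $\log|d|\le\lambda^3$ and $\|Y\|_{L^2\to H^2}\le C\lambda^2$. Moreover
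$$P^{-1}=Y\cM^{-1}Y^t+(\Pi'P\Pi')^{-1}\Pi',\qquad\cM^{-1}=\Pi P^{-1}\Pi .$$

Let $\partial_f$ denote the derivative with respect to $a$ in the direction $f$. Since $\Pi'PY=0$, we have $\partial_f\cM=2i\tau Y^tfY$, and $\|\partial_f\partial_{f'}\cM\|\le C\|f\|_\infty\|f'\|_\infty$. Let $\mathsf G(z,z')$ be the kernel of $Y\cM^{-1}Y^t$. It is symmetric, so
\begin{equation}\label{e:hess}
\partial_f\partial_{f'}\log d=4\tau^2\iint f(z)f'(z')\mathsf G(z,z')^2\,dz\,dz'+\tr(\cM^{-1}\partial_f\partial_{f'}\cM).
\end{equation}

\emph{The Hessian controls the resolvent.} Put $\mathsf g=\|\mathsf G\|_{L^2(M\times M)}$. Then $\mathsf g\ge\|\cM^{-1}\|_\HS$ and $\|P^{-1}\|\le1+\mathsf g$. The bound on $Y$ gives $\|\mathsf G\|_\infty\le C\lambda^4\mathsf g$ and $\|\mathsf G\|_{H^1}\le C\lambda^2\mathsf g$. Hence $\|\mathsf G^2\|_{H^1}\le C\lambda^6\mathsf g^2$. On the other hand $\|\mathsf G^2\|_{L^2}\ge c\,\mathsf g^2$, by the Cauchy--Schwarz inequality.

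So at least half of the $L^2$ norm of $\mathsf G^2$ is carried by the $e_i\otimes e_j$ with $\mu_i,\mu_j\le\lambda^7$. Let $f$ range over the corresponding nonzero functions $e_i\pm e_j$, normalized in $L^\infty$. By \eqref{e:hess} and polarization,
$$\mathsf g^2\le\lambda^C\Big(\mathsf g+\sum_f|\partial_f^2\log d|\Big).$$
Therefore
\begin{equation}\label{e:ctrl}
\|P^{-1}\|^{2/3}\le\lambda^{C}\Big(1+\sum_f|\partial_f^2\log d|^{1/3}\Big).
\end{equation}

\emph{Averaging the Hessian.} Let $a$ be real and lie in a fixed ball of $L^\infty$. For a large enough fixed constant $t_*$, the operator $P$ with damping $a+t_*$ satisfies $\Im\la Pu,u\ra\ge\|u\|^2$. So $\|\cM^{-1}\|\le1$ and $|d(a+t_*)|\ge1$. Lemma \ref{l:pot} gives
$$\int_{-1}^1\big|\log|d(a+t_1)|\big|\,dt_1\le C\lambda^3 .$$
Apply the lemma again to $t_2\mapsto d(a+t_1+t_2f)$, with $B=\lambda^3+\big|\log|d(a+t_1)|\big|$. We get
\begin{equation}\label{e:plane}
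\int_{-1}^1\!\int_{-1}^1\big|\partial_f^2\log d(a+t_1+t_2f)\big|^{1/3}dt_1\,dt_2\le C\lambda^3 .
\end{equation}

Condition on all the random variables except $\omega_0,\omega_i,\omega_j$. The damping then ranges over a subset, bounded in $L^\infty$, of an affine space of dimension at most $3$. The directions of this space include $1$ and $f$. The conditional law has density at most $(2+\lambda^7)^{3\ell(\lambda^7)}$ with respect to Lebesgue measure. Integrating \eqref{e:plane} over a slightly larger bounded set, and using translation invariance, we find
$$\mathbb E|\partial_f^2\log d|^{1/3}\le\lambda^{C\ell(\lambda^7)} .$$
There are at most $\lambda^C$ functions $f$, so \eqref{e:ctrl} proves \eqref{e:mom}.
\end{proof}

\section{The lower bound}\label{s:low}
We first choose $\ell$. A subscript $a$ now indicates the damping used to define $p,\eta,\beta$. For integers $L,L'\ge1$, let $\mathcal K_{L,L'}$ be the set of smooth real $a$ such that
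$$\|a\|_\infty\le L,\qquad\|a\|_{H^{16L+20}}\le L',\qquad p_a(1)-\bar a\ge1/L' .$$
These sets cover all nonconstant smooth dampings. Every sequence in $\mathcal K_{L,L'}$ has a subsequence converging uniformly to a function that is not cohomologous to a constant. Along it $p_a$ converges locally uniformly, so $p_a'$ converges too, by convexity.

Arguing by contradiction, we deduce from Theorem \ref{t:sing}(i) that for fixed $L,L',s,\eps,K$, the following holds for large $\lambda$, uniformly in $a\in\mathcal K_{L,L'}$.
\begin{quote}
$(*)$ For some $t\in[Kn/2,Kn]$, we have $\|e^{-it\cA}g(\cA)w\|\ge e^{(\beta_a(s)-\eps)t}\|w\|$ on a subspace of dimension at least $\lambda^{2-\eta_a(s)-\eps}$.
\end{quote}
Restrict $s$ and $\eps$ to rational values, so that there are countably many choices of $(L,L',s,\eps)$. A diagonal argument gives a nondecreasing function $K(\lambda)\le\log\lambda$, tending to infinity, such that for each choice $(*)$ holds with $K=K(\lambda)$ for all large $\lambda$. We take $\ell\to\infty$ so slowly that
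$$\ell(\lambda^7)=o(K(\lambda)).$$
This choice depends only on $M$.

Now let $a$ be nonconstant and satisfy the conclusion of Proposition \ref{p:res}; this holds almost surely. Fix rational $s\in\,]0,1[$ and a small rational $\eps>0$, and write $\beta=\beta_a(s)$. Let $\lambda\in2^{\mathbb N}$ be large.

The rectangle $\Omega_\lambda$ contains $O(\lambda^2)$ eigenvalues. So we can choose
$$x_1\in[0.5\lambda,0.9\lambda],\qquad x_2\in[2.1\lambda,3\lambda],\qquad\beta'\in[\beta-3\eps,\beta-2\eps]$$
such that the boundary of $U=[x_1,x_2]+i[\beta',L_0]$ is at distance at least $\lambda^{-3}$ from the spectrum. Away from the spectrum, $\|(\cA-\tau)^{-1}\|^{2/3}$ is subharmonic. The mean value inequality and Proposition \ref{p:res} give
$$\|(\cA-\tau)^{-1}\|\le\lambda^{C\ell(\lambda^7)}\qquad\text{on }\partial U .$$

In \eqref{e:Cauchy}, with $t$ as in $(*)$, deform the upper line so that it passes below $U$. The residues form an operator whose rank is at most the number $N$ of eigenvalues in $U$. On the vertical sides of $U$, and on the rest of the upper line, $g$ is $O(e^{-c\lambda})$ and integrable, while $t\le n^2$. These parts are negligible. The lower side of $U$ and the lower line contribute at most
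$$\lambda^{C\ell(\lambda^7)}e^{(\beta-2\eps)t}<\tfrac12e^{(\beta-\eps)t},$$
because $e^{\eps t}\ge\lambda^{\eps K(\lambda)/2}$.

The sum of the residues is therefore injective on the subspace in $(*)$. We conclude that
$$\sharp\{\tau:\ 0\le\Re\tau\le3\lambda,\ \Im\tau\ge\beta_a(s)-3\eps\}\ge N\ge\lambda^{2-\eta_a(s)-\eps}.$$
The counting function is monotone in $\lambda$, so the restriction to powers of $2$ is harmless. Given $s_0\in\,]0,1[$, take $s>s_0$ and $\eps$ with $\beta_a(s)-3\eps\ge\beta_a(s_0)$, and let $s\to s_0$. This gives the first lower bound of Theorem \ref{t:main}. The second follows by applying the first to $-a$, which is a random damping of the same form. The theorem is proved.\qed

\section{Symbol classes}\label{s:symb}
For $0\le\delta<\frac12$, let $S_\delta$ be the class of functions supported in a fixed compact subset of $T^*M\setminus0$ whose derivatives of order $j$ are $O(h^{-\delta j})$. Put $\Psi_\delta=\Op_h(S_\delta)+\Oh$. We use the following standard facts \cite{Zw,DG}.

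The elements of $\Psi_\delta$ are uniformly bounded on $L^2$. Their products have the usual asymptotic expansions. In particular $[\Psi_\delta,\Psi_\delta]\subset h^{1-2\delta}\Psi_\delta$, and elliptic operators have microlocal parametrices. If $\phi\in C_0^\infty(]0,\infty[)$, then $\phi(h\Lambda)\in\Psi_0$.

Extend $G^t$ to $T^*M\setminus0$ as the Hamiltonian flow of $|\xi|$. On compact sets, its derivatives of order $j$ are $O(e^{j|t|})$. Egorov's theorem up to the Ehrenfest time then takes the following form. Let $c\le\delta'<\delta<\frac12$, and let $B\in\Psi_c$ have principal symbol $f$. For $|t|\le(\delta'-c)n$, the operators $e^{it\Lambda}Be^{-it\Lambda}$ are bounded in $\Psi_\delta$ and have principal symbol $f\circ G^t$. The proof in \cite{DG} is written for $c=0$. It applies unchanged to $c>0$, since it uses only the bounds on the derivatives of the transported symbols.

Fix $\delta\in\,]\rho/2,1/2[$. Let $y$ be a compactly microlocalized family of polynomially bounded norm. We say that $y$ is \emph{localized} on $X\subset T^*M$ if $\Op_h(f)y=\Oh$ whenever $f\in S_\delta$ vanishes on the $h^\delta$-neighbourhood of $X$. A Gaussian wave packet is localized at its centre. Put
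$$\tilde Q=\int_{-T/2}^{T/2}q(u)\,du=e^{\mp iT\Lambda/2}Q_\pm e^{\pm iT\Lambda/2},\qquad\tilde S=\int_{-T/2}^{T/2}q\circ G^u\,du .$$

\begin{lem}\label{l:ell}
Suppose that $y$ is localized on $X\subset\{\frac14\le|\xi|\le4\}$, and that $\tilde S=z_0+O(1)$ on $X$ for some number $z_0$. Then $\one(|\tilde Q-z_0|\ge\delta_0n)\,y=\Oh$.
\end{lem}
\begin{proof}
Near $X$, the operator $\tilde Q/n\in\Psi_\delta$ has principal symbol $\tilde S/n$. The Lipschitz constant of $\tilde S$ is $O(h^{-\rho/2})$, so $\tilde S=z_0+O(1)$ also on the $3h^\delta$-neighbourhood of $X$. Let $\mu$ be an eigenvalue of $\tilde Q$ with $|\mu-z_0|\ge\delta_0n$. Then $(\tilde Q-\mu)/n$ is uniformly elliptic on that neighbourhood, and a parametrix gives $y=(\tilde Q-\mu)y'+\Oh$. So the projection of $y$ on the eigenspace of $\mu$ is $\Oh$, uniformly in $\mu$. The operator $\tilde Q$ has rank $O(\lambda^2)$, so we may sum over $\mu$.
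\end{proof}

\section{Appendix: proof of Lemma \ref{l:plane}}
Use the upper half-plane, with the origin at $i$ and $b$ at infinity, and write $z=X+ie^Y$. Then $\mathsf P(z,b)=e^Y$ and
$$\Delta+\tfrac14=e^{Y/2}(\partial_Y^2+e^{2Y}\partial_X^2)e^{-Y/2}.$$
Put $\zeta=Y-t$. The function
$$u(t)=e^{Y/2+ir(Y-t)}A(t,\zeta,X)$$
solves $(\partial_t^2-\Delta-\frac14)u=0$ exactly when
$$2ir\,\partial_tA=\big(\partial_t^2-2\partial_t\partial_\zeta-e^{2(t+\zeta)}\partial_X^2\big)A .$$
We solve this by a series $A\sim\sum A_j$. Take $A_0=\chi$, expressed in the variables $(\zeta,X)$. Define $A_{j+1}$ by inserting $A_j$ on the right and integrating from $A_{j+1}|_{t=0}=0$. By induction, $A_j$ is supported in $\supp A_0$, and it is $O((he^{2t})^j)$ together with all its derivatives in $(t,\zeta,X)$. For $0\le t\le T/2$ we have $he^{2t}\le h^{1-\rho}$. An asymptotic sum therefore solves the equation modulo $\Oh$.

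Let $\tilde u(t)$ be the sum of the $\Gamma$-translates of $u(t)$, so that $\tilde u(0)=y_{r,b}$. Modulo $\Oh$ it has frequencies comparable to $\lambda$, where $\Lambda^2=-\Delta-\frac14$. By Duhamel's formula,
$$\tilde u(t)=e^{-it\Lambda}u_++e^{it\Lambda}u_-+\Oh .$$
For $0\le t\le1$, the $t$-derivatives of $e^{irt}\tilde u(t)$ are bounded. Integrate $e^{-it\Lambda}\tilde u(t)$ against a test function on $]0,1[$ with integral $1$. The result is $u_-+\Oh$ by the last formula, and it is $\Oh$ by integration by parts. Hence
$$e^{-iT\Lambda/2}y_{r,b}=\tilde u(T/2)+\Oh .$$

Apply the isometry $z\mapsto e^{-T/2}z$. Up to a polynomially bounded factor, $u(T/2)$ becomes $e^{irY}$ times an amplitude supported in a fixed compact set, whose derivatives of order $j$ are $O(h^{-\rho j/2})$. By stationary phase, $\tilde u(T/2)$ is localized on the projection to $T^*M$ of the covectors $hr\,dY$ based in $\supp u(T/2)$.

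These covectors are the images under $G^{T/2}$ of covectors based in $\supp\chi$ and pointing to $b$. On them $\tilde S=z_0+O(1)$, where $z_0$ is the integral of $q$ along the ray of length $T$ from the origin towards $b$. Since $|z_0-S(b)|\le\delta_0n$, Lemma \ref{l:ell} completes the proof.\qed

\end{document}
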